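\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title[An irrational moduli space of spin curves]{An irrational moduli space of spin curves\\
and plane quartics\\
in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14H10, 14E08, 14G17}

\begin{abstract}
We show that the moduli space of complex odd spin curves of genus $3$ with
$11$ marked points is rationally connected but not rational. The proof uses
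plane quartics in characteristic $2$.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{section}{Introduction}
Igusa's work \cite{Igusa} on binary sextics shows that the moduli space
$\cM_2$ is rational. Many other moduli spaces of curves of low genus have
since been proved rational, among them $\cM_3$ by Katsylo \cite{Katsylo},
the spaces $\cM_{3,n}$ with $n\leq 14$ by Casnati and Fontanari \cite{C-F},
and the space of even spin curves of genus $4$ by Takagi and Zucconi
\cite{T-Z}. In large genus the spaces $\cM_{g,n}$ are of general type. So are
the spaces $\cS^{\pm}_{g,n}$ of $n$-pointed curves with an even or odd theta
characteristic, for which we refer to Farkas and Verra \cite{F-V1,F-V2}.

In these series irrationality has been proved by producing holomorphic or
pluricanonical forms, and such forms exclude rational connectedness as well.
To our knowledge no rationally connected $\cM_{g,n}$ or $\cS^{\pm}_{g,n}$ was
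known to be irrational. (For abelian surfaces with level structure there is
an example: Gross and Popescu \cite{G-P} identified one such moduli space
birationally with Klein's cubic threefold.)

In characteristic $2$ a moduli space can carry tensors that have no
counterpart over $\CC$. Cl\'ery and van der Geer \cite{C-vdG} met this
phenomenon when they determined the ring of Siegel modular forms of degree $2$
over $\FF_2$: the equation of a curve of genus $2$ gave them regular
vector-valued forms whose weights are impossible in characteristic $0$.
Here we obtain a tensor of this kind from the equation of a plane quartic
with a bitangent, and we use it to settle a rationality problem over $\CC$.

\begin{theorem}\label{main}
The complex moduli space $\cS^-_{3,11}$, of dimension $17$, is rationally
connected but not rational. More precisely, every dominant rational map
$Y\times\PP^1\dashrightarrow \cS^-_{3,11}$ with $\dim Y=16$ has even degree.
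\end{theorem}

For $4\leq n\leq 10$ the space $\cS^-_{3,n}$ is easily seen to be rational.
For $n=11$ it is birational to an explicit conic bundle $V$ over a rational
variety. Modulo $2$ the generic conic becomes a double line, and we deduce
Theorem~\ref{main} from the following result.

\begin{theorem}\label{tensor}
In characteristic $2$ there is a non-zero rational section of
$(\Omega^{17}_V\otimes\Omega^{17}_V\otimes\Omega^{15}_V)^{\otimes 308}$
that is regular on every smooth variety birational to $V$. In particular,
$V$ is not separably uniruled.
\end{theorem}

The idea of proving irrationality through differential forms on an inseparable
degeneration is due to Koll\'ar \cite{Kollar1}, who applied it to conic
bundles in \cite{Kollar2}. He can choose general equations, so that the
singularities are mild. Our variety has no parameters, and we do not resolve
its singularities. Instead we bound the order of the tensor along an arbitrary
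divisorial valuation. The tools are the Cartier operator, used as in Fedder's
criterion \cite{Fedder}, and the fact that in characteristic $2$ the
Hessian matrix of a quartic depends linearly on the squares of the coordinates.
\end{section}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{section}{Quartics with a bitangent}
Let $k$ be an algebraically closed field. A configuration
$p=(p_1,\ldots,p_{11})$ of points of $\PP^2$ is stable if no four of the
points coincide and no eight are collinear. Since $11$ is prime to $3$,
semistable configurations are stable. By \cite[Ch.~3]{GIT} the set $U$ of
stable configurations is therefore a Zariski locally trivial
${\rm PGL}(3)$-bundle over a smooth projective variety. Thus
$$
T=(U\times\check{\PP}^2)/{\rm PGL}(3),
$$
the space of eleven points and a line $\ell$, is a smooth projective rational
variety of dimension $16$. Let $f:\PP(\cE)\to T$ be the $\PP^2$-bundle of
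effective divisors of degree $2$ on $\ell$; here $\PP(\cE)$ parametrizes lines
in a vector bundle $\cE$.

For computations we fix $\ell=\{z=0\}$. Then $U\to T$ is a Zariski locally
trivial bundle whose fibre is the stabilizer $H$ of $\ell$. The pullback of
$\PP(\cE)$ is $U\times\PP^2$, where the second factor parametrizes binary
quadratic forms $q$. A quartic with bitangent $\ell$ has an equation
$$
F=q^2+z\,G
$$
with $G$ a cubic. Let $m_1,\ldots,m_{10}$ be the cubic monomials and put
$z_i=z(p_i)$. If $F$ passes through the $p_i$, then the determinant
$$
\Phi=\det\big(q(p_i)^2,\,z_im_1(p_i),\ldots,z_im_{10}(p_i)\big)_{i}
=\sum_{j=1}^{11}\pm\, q(p_j)^2M_j\prod_{i\neq j}z_i \eqno(1)
$$
vanishes. Here $M_j=\det(m_r(p_i))_{i\neq j}$. The form $\Phi$ descends to a
section of $\cO(2)\otimes f^*N$ for a line bundle $N$ on $T$.

Put $z_1=z_2=z_3=\epsilon$ in (1), keep the other coordinates general, divide
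by $\epsilon^2$ and set $\epsilon=0$. The result is a combination of
$q(p_1)^2,q(p_2)^2,q(p_3)^2$ with non-zero coefficients. So the geometric
generic fibre of $\{\Phi=0\}\to T$ is a smooth conic if ${\rm char}(k)\neq2$
and a double line if ${\rm char}(k)=2$. In either case exactly one component
$V$ of $\{\Phi=0\}$ dominates $T$. We write
$\tilde V\subset U\times\PP^2$ for its pullback.

\begin{lemma}\label{model}
Over $\CC$ the space $\cS^-_{3,11}$ is birational to $V$ and is rationally
connected.
\end{lemma}
\begin{proof}
A general point of $\cS^-_{3,11}$ is a smooth plane quartic $C$ with a
bitangent and eleven general points, up to projective equivalence. The points
do not lie on a cubic, so $p$ and $q$ determine $G$. We get a generically
injective map to $\{\Phi=0\}$, and by dimension its image is dense in a
component. Eleven general points of $C$ impose independent conditions on
quartics, and the forms $q^2$ and $zG$ span all quartics. Hence
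$\Phi(p,\cdot)\neq0$, and the component is $V$. A conic bundle over a rational
variety is rationally connected by \cite{GHS}.
\end{proof}

For $4\leq n\leq10$ the same description shows that $\cS^-_{3,n}$ is
rational: one fixes four of the points, chooses the others and $\ell$ and
$q$ freely, and solves $n$ independent linear equations for $G$.

For a subset $J\subset\{1,\ldots,11\}$ with six elements let $C_J$ be the
determinant that vanishes when these six points lie on a conic. There are
$462$ such subsets. The equations $z_i=0$ and $C_J=0$ define divisors on $T$.

\begin{lemma}
In ${\rm Pic}(T)$ we have
$$
308\,(3K_T+3N-2\det\cE)=420\sum_i[z_i=0]+\sum_J[C_J=0]. \eqno(2)
$$
\end{lemma}
\begin{proof}
As ${\rm PGL}(3)$ has no characters, we may check this in
${\rm Pic}(U\times\check\PP^2)=\ZZ^{12}$. Write $(a;b)$ for the class of
degree $a$ in $\ell$ and degree $b$ in each point. The left side does not
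change if we twist $\cE$. So we may take $\cE={\rm Sym}^2(\cO^3/\cO(-1))$ on
$\check\PP^2$, with determinant $(3;0)$. Then $N=(10;4)$ by (1), and
$K_T=(-3;-3)$. The left side is $308\,(15;3)=(4620;924)$. Each index lies in
$252$ of the sets $J$, so the right side is $420\,(11;1)+(0;504)$.
\end{proof}
\end{section}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{section}{Differential forms in characteristic $2$}
From now on ${\rm char}(k)=2$, and $K=k(\tilde V)$. For each $i$ we choose
homogeneous coordinates on $\PP^2$ over $k$, write $p_i=(x_i,y_i,1)$, and
evaluate forms and their derivatives at $p_i$ in this chart. We set one
coefficient of $q$ equal to $1$ and call the other two $a$ and $b$. For a set
$I$ of indices we put $dp_I=\bigwedge_{i\in I}dx_i\wedge dy_i$.

There is a unique $F=q^2+zG$ over $K$ that vanishes at all $p_i$. The singular
locus of a quartic has at most six points or lies on a conic. So $F$ is smooth
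at some $p_j$, and by symmetry at every $p_j$. From (1) we get
$$
(\Phi_{x_j},\Phi_{y_j})=M_j\prod_{i\neq j}z_i\cdot(F_x(p_j),F_y(p_j))\neq0.
\eqno(3)
$$
Thus $\{\Phi=0\}$ is generically smooth along $\tilde V$. On the other hand
$\Phi_a=\Phi_b=0$. It follows that
$$
\Omega^1_K=\cL\oplus K\,da\oplus K\,db,
$$
where $\cL$ is spanned by the $dx_i,dy_i$ and has dimension $21$. The
coefficients of $G$ are functions of $p,a^2,b^2$, so their differentials lie
in $\cL$. With $I$ the complement of $\{j\}$ we define
$$
\eta=\frac{dp_I\wedge dx_j}{\Phi_{y_j}}=\frac{dp_I\wedge dy_j}{\Phi_{x_j}},
\qquad \omega=da\wedge db\wedge\eta .
$$
These forms are non-zero and do not depend on $j$.

The same formulas, with local coordinates on $T$, define forms $\eta_V$ and
$\omega_V$ on $V$ of degrees $15$ and $17$. They are local generators of
invertible sheaves of rational forms, with classes
$$
\cO(2)+f^*(K_T+N)\quad\text{and}\quad\cO(-1)+f^*(K_T+N-\det\cE).
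$$
So $\omega_V^{\otimes2}\otimes\eta_V$ generates $f^*(3K_T+3N-2\det\cE)$.
By (2) there is a rational tensor $\tau$ that near every point of $V$ has the
shape
$$
\tau=\text{unit}\cdot\prod_i z_i^{420}\prod_JC_J\cdot
(\omega_V^{\otimes2}\otimes\eta_V)^{\otimes308}. \eqno(4)
$$
This is the tensor of Theorem~\ref{tensor}.

Let $v$ be a divisorial valuation of $K$ that has a centre on $\tilde V$. Let
$\cO$ be its ring and $\pi$ a uniformizer, with $v(\pi)=1$. We use charts in
which $x_i,y_i,a,b\in\cO$; a change of such charts multiplies $\eta$ and
$\omega$ by units. The valuation of a polynomial or matrix is the minimum over
its coefficients, and a bar denotes reduction modulo $\pi$. The configuration
$\bar p$ is stable. For an $r$-form $\alpha$ let $\nu(\alpha)$ be the largest
$n$ with $\alpha\in\pi^n\Omega^r_{\cO}(\log\pi)$. Then
$$
\nu(\alpha\wedge\beta)\geq\nu(\alpha)+\nu(\beta),\qquad \nu(dg)\geq v(g),
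$$
and the usual order of $\alpha$ along $v$ is at least $\nu(\alpha)-1$. We put
$$
\zeta=\sum_iv(z_i),\qquad \gamma=\frac1{308}\sum_Jv(C_J),\qquad
E=2\nu(\omega)+\nu(\eta)+\frac{15}{11}\zeta+\gamma .
$$

\begin{proposition}\label{key}
Either $\eta$ and $\omega$ are both regular along $v$, or $E\geq3$.
\end{proposition}

The proof is completed in Sections~\ref{nonsquare} and~\ref{square}. We first
split $E$ into a part that depends only on the points and a part that depends
on the quartic.

Let $|I|\leq10$. An \emph{$I$-minor} is a maximal minor $M$ of the matrix
$(m_r(p_i))_{i\in I}$. We set
$$
A(I)=\nu(dp_I)-\min_Mv(M),\qquad \zeta_I=\sum_{i\in I}v(z_i),\qquad
\Theta(I)=3(A(I)-\zeta_I)+\frac{15}{11}\zeta .
$$
Let $\lambda\geq0$ be such that $F^*=\pi^\lambda F$ has valuation $0$, and put
$\rho=\nu(\omega)-\nu(\eta)\geq0$. Differentiating $F(p_j)=0$ gives
$$
z_j\,(dG)(p_j)+F_x(p_j)\,dx_j+F_y(p_j)\,dy_j=0, \eqno(5)
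$$
where $dG$ is obtained by applying $d$ to the coefficients of $G$. So there is
a form $\alpha_j$ with $dx_j\equiv F_y(p_j)\alpha_j$ and
$dy_j\equiv F_x(p_j)\alpha_j$ modulo the coefficients of $dG$. We say that
$j\notin I$ has \emph{cost at most $c$} if $\alpha_j$ is congruent to a form
$\beta$ with $\nu(\beta)\geq\lambda-c$, modulo the coefficients of $dG$ and
the $dx_i,dy_i$ with $i\in I$.

\begin{lemma}\label{split}
If each $j\notin I$ has cost at most $c_j$, then
$$
E\geq3\lambda+\Theta(I)+2\rho+\gamma-3\sum_{j\notin I}c_j .
$$
\end{lemma}
\begin{proof}
The space $\cL$ is generated by the $dx_i,dy_i$ and the ten coefficients of
$dG$, subject to the eleven independent relations (5). The wedge of $21$ of
these generators, divided by the complementary minor of the matrix of
relations, does not depend on the choice of the generators. By (3) it equals
$\eta$. For a non-zero $I$-minor $M$ this gives
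$$
\eta=\frac{dp_I}{M\prod_{i\in I}z_i}\wedge\bigwedge_g dg\wedge
\bigwedge_{j\notin I}\alpha_j, \eqno(6)
$$
where $g$ runs through the $10-|I|$ coefficients of $G$ whose monomials do not
occur in $M$. We have $\nu(dg)\geq-\lambda$, and there are $11-|I|$ forms
$\alpha_j$. Hence $\nu(\eta)\geq A(I)-\zeta_I+\lambda-\sum c_j$.
\end{proof}

Nine of the fifteen quartic monomials are not squares. Let $e$ be the least
valuation of their coefficients in $F^*$. The Hessian matrix of $F^*$ has zero
diagonal. Its other entries are linear forms in the squares of the
coordinates, and the coefficients of these forms are exactly those nine
coefficients. Let $h_j\geq e$ be the valuation of the Hessian matrix at $p_j$.

\begin{lemma}\label{hessian}
The index $j$ has cost at most $h_j$. The points $\bar p_j$ with $h_j>e$ are
those lying in a certain proper linear subspace of the plane. In particular
there are at most seven of them.
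\end{lemma}
\begin{proof}
Only the first statement needs proof. In coordinates $(x,y,w)$, Euler's
relation gives $wF_{xw}=F_x+yF_{xy}$ and $wF_{yw}=F_y+xF_{xy}$. So $h_j$ is the
least valuation of $F^*_x,F^*_y,F^*_{xy}$ at $p_j$. Since $F_{xx}=F_{yy}=0$,
modulo $dG$ we have
$$
F_y(p_j)\alpha_j\equiv dx_j,\qquad F_x(p_j)\alpha_j\equiv dy_j,\qquad
F_{xy}(p_j)\alpha_j\equiv du/u,
$$
where $u$ is a non-zero one of $F_x(p_j),F_y(p_j)$. All three right sides have
$\nu\geq0$.
\end{proof}

\begin{lemma}\label{rho}
Let $r_1,r_2,r_3$ be a basis, over $\cO\cap k(p)$, of the linear forms on
binary quadrics. Then $\rho\geq v(r_1(q))+v(r_2(q))$.
\end{lemma}
\begin{proof}
In terms of the coefficients of $q$ we have
$da\wedge db=q_0\,dq_1\wedge dq_2+q_1\,dq_2\wedge dq_0+q_2\,dq_0\wedge dq_1$.
The differentials of the coefficients of the $r_i$ lie in $\cL$, and
$\cL\wedge\eta=0$. So in $\omega$ we may replace the $q_i$ by the $r_i(q)$, up
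to a unit.
\end{proof}
\end{section}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{section}{Cubics and the Cartier operator}
In this section we bound $A(I)$ from below. We call $\bar p_i$ the
\emph{position} of $i$, and we apply words such as ``collinear'' to indices
through their positions. A \emph{triple} is a set $\Delta$ of three indices
with the same position. Its \emph{depth} $\delta(\Delta)\geq1$ is the minimum
of $v(x_i-x_j)$ and $v(y_i-y_j)$ for $i,j\in\Delta$, in a common chart.

Choose a general closed point of the centre of $v$ on $U$. It has the same
coincidences, collinearities and incidences with $\ell$ as $\bar p$, and in
this section we use it in place of $\bar p$. We centre the chart $(x_i,y_i)$
at the position of $i$, using the same chart for indices with the same
position.

\begin{lemma}\label{cartier}
If a polynomial $g\in k[x_i,y_i:i\in I]$ contains a square-free monomial with
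non-zero coefficient, then $\nu(dp_I)\geq v(g)$.
\end{lemma}
\begin{proof}
Take a $2$-basis $s_1=\pi,s_2,\ldots,s_{23}$ of $\cO$ in which the $s_i$ with
$i>1$ are units. Write a closed form $\alpha$ as a sum of terms
$c^2s^n\,d\log s_{i_1}\wedge\cdots\wedge d\log s_{i_r}$ with
$n\in\{0,1\}^{23}$. Then $\nu(\alpha)$ is the least $v(c^2s^n)$. The Cartier
operator $\mathcal C$ discards the terms with $n\neq0$ and replaces $c^2$ by
$c$ in the others. Hence $\nu(\mathcal C\alpha)\geq\nu(\alpha)/2$.

After multiplying $g$ by some of the variables we may assume that it contains
the product of all of them. Then $\mathcal C(g\,dp_I)=u\,dp_I$ for a polynomial
$u$ with non-zero constant term, and such a $u$ is a unit of $\cO$. So
$\nu(dp_I)\geq(v(g)+\nu(dp_I))/2$.
\end{proof}

Let $m$ be a line, given by $y_i=0$ in the charts centred on it. We call a set
$R\subset I$ of at most four indices on $m$ \emph{admissible} if
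\begin{itemize}
\item[(a)] it contains one or two elements of each triple of $I$ on $m$, and
\item[(b)] in case $|I|=10$, the set $I\setminus R$ is not collinear.
\end{itemize}

\begin{lemma}\label{rado}
Let $R$ be admissible. There are linearly independent functionals $\phi_i$
$(i\in I)$ on the space of cubics, where $\phi_i$ is the coefficient of a
monomial $t_i\in\{1,x_i,y_i,x_iy_i\}$ in the chart of $i$, and
$t_i\in\{1,x_i\}$ for $i\in R$.
\end{lemma}
\begin{proof}
By Rado's theorem \cite{Rado} it suffices to show, for each $J\subset I$, that
the functionals allowed for the indices in $J$ have rank at least $|J|$. Those
allowed for $J\cap R$ factor through restriction to $m$, and by Hermite
interpolation they have rank at least $|J\cap R|$. So we may assume that
$J'=J\setminus R$ is not empty.

Suppose that $J'$ occupies one position. If it is off $m$, its functionals have
rank $4$ on the cubics divisible by $m$. If it is on $m$, they have rank $2$ on
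these cubics, and $|J'|\leq2$ by (a). In both cases we are done.

Suppose that $J'$ spans a line $m'$. The cubics killed by its functionals are
those divisible by $m'^2$, so the rank is $7$. This suffices if $J$ lies on
$m'$. Otherwise an element of $J\cap R$ off $m'$ raises the rank to $9$, and
$|J|\leq9$ by (b).

Finally suppose that $J'$ is not collinear. A non-zero cubic singular at three
non-collinear points is the triangle that they span. Its $xy$-coefficient at a
vertex is non-zero. So the rank is $10$.
\end{proof}

The coefficient of $t=\prod t_i$ in an $I$-minor is the corresponding minor
of $(\phi_i(m_r))$. Thus the $\phi_i$ are independent if and only if some
$I$-minor $M$ contains the monomial $t$.

\begin{lemma}\label{admissible}
If $R$ is admissible for the line $\ell$, then
$A(I)\geq\zeta_R+\sum_{\Delta\subset I}\delta(\Delta)$, where $\Delta$ runs
through the triples.
\end{lemma}
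\begin{proof}
Take $t$ and $M$ as above. The three functionals of a triple are distinct, so
the triple has an index $i$ with $t_i$ free of $x$. If it has a second such
index, call that index $j$. Otherwise the other two monomials are $x$ and $xy$.
One of them equals $xt_i$, and we let $j$ be the index of the other one.
Consider
$$
g=M\prod_{r\in R}y_r\prod_\Delta(x_i-x_j)
$$
and the square-free monomial $t\prod_Ry_r\prod_\Delta x_i$. A term of the
product that uses some $x_j$ contributes nothing to its coefficient: in the
first case $x_j$ does not occur in the monomial, and in the second case the
contribution is a determinant with two equal rows. So the coefficient is that
of $t$ in $M$. Now apply Lemma~\ref{cartier}.
\end{proof}

\begin{proposition}\label{points}
Let $|I|\leq10$.
\begin{itemize}
\item[(i)] We have $\Theta(I)\geq3\sum_{\Delta\subset I}\delta(\Delta)$.
\item[(ii)] Suppose that $I$ contains no triple and has at most four indices on
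$\ell$. Then $A(I)\geq\zeta_I$, unless $|I|=10$ and the indices of $I$ off
$\ell$ lie on a line $m'$. In that case $A(I)\geq\zeta_I-v(z_i)$ for each
$i\in I$ on $\ell\setminus m'$.
\item[(iii)] Suppose that $I$ contains no triple. If two of its indices have the
same position, then $A(I)\geq1$. If five are collinear, or if $|I|=10$ and the
reductions lie on a conic, then $A(I)\geq2$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $n\leq7$ be the number of indices of $I$ on $\ell$. We form an admissible
$R$ by omitting some of them.

Let $n\leq4$. If there is a triple on $\ell$, omit its element with least
$v(z_i)$. Condition (b) holds, since otherwise nine points would be collinear.
If there is no triple on $\ell$, omit nothing, unless $|I|=10$ and the indices
off $\ell$ lie on a line $m'$. In that case at least three indices lie on
$\ell\setminus m'$, and we may omit any one of them. This proves (ii), and
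shows that we can arrange $\zeta_R\geq\frac23\zeta_I$.

Let $n=5,6$ or $7$. Place the $n$ indices on a circle so that those with the
same position are consecutive. Omit the indices marked $1$ in a rotation of the
word
$$
00101,\qquad 001001,\qquad 0010101
$$
respectively. Condition (a) is clear. If (b) fails, all omitted indices have
the same position. This forces $n=5$ and the position to carry a triple, and
then eight points are collinear. So every rotation is admissible, and by
averaging one of them has $\zeta_R\geq\frac47\zeta_I$.

Since $\frac97<\frac{15}{11}$, statement (i) follows from
Lemma~\ref{admissible} for all $n$.

For (iii) we apply Lemma~\ref{cartier} to the product of an $I$-minor $M$ with
one or two polynomials of positive valuation. If $i$ and $j$ have the same
position, take a general line $m$ through it and $R=\{i,j\}$. Then $M(y_i-y_j)$
contains $ty_i$.

Suppose that at least five indices lie on a line $m$. We take four of them as
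$R$. If $|I|=10$ and the indices off $m$ span a line $m'$, we make sure to
leave out an index off $m'$. Then $R$ is admissible. Its four functionals span
the dual of the space of cubics on $m$. So we may assume that $R=\{1,2,3,4\}$,
that $1$ and $2$ have different positions, and that $t_1=t_2=1$. When the
variables of $1$ and $2$ are set to zero, the polynomial
$M\det(p_1,p_2,p_3)\det(p_1,p_2,p_4)$ becomes a non-zero constant times
$My_3y_4$. So it contains $ty_3y_4$.

It remains to treat ten indices on a smooth conic $Q$. Choose a set $J$ of five
indices with distinct positions, such that the other five also have distinct
positions. Take charts in which $y_i=0$ is tangent to $Q$. Put $t_i=1$ for
$i\in J$. For two further indices $i=r,s$ put $t_i=x_i$ if the position of $i$
occurs in $J$, and $t_i=1$ otherwise. For the last three put $t_i=y_i$. The
first seven functionals force a cubic to be divisible by $Q$, and the last
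three kill the linear factor. So some $I$-minor $M$ contains $t$. When the
variables of $J$ are set to zero, $C_{J\cup\{r\}}C_{J\cup\{s\}}$ becomes a
non-zero constant times $Q(p_r)Q(p_s)$. Modulo the squares of the variables
this is a unit times $y_ry_s$. Hence $MC_{J\cup\{r\}}C_{J\cup\{s\}}$ contains a
square-free monomial.
\end{proof}
\end{section}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{section}{Quartics that do not reduce to a square}\label{nonsquare}
We prove Proposition~\ref{key} when $e=0$. Let $I=\{i:h_i>0\}$. By
Lemma~\ref{hessian} this set is collinear, and all other indices have cost at
most $0$. Lemma~\ref{split} gives
$$
E\geq3\lambda+\Theta(I)+2\rho .
$$
By Proposition~\ref{points}(i) we may assume that $\lambda=0$ and that $I$
contains no triple.

Suppose that $\zeta>0$. Every $\bar p_i$ on $\ell$ is a root of $\bar q$.
Lemma~\ref{rho}, with $r_1(q)=q(p_i)$, gives $\rho\geq1$. There are at most two
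positions on $\ell$ and $|I|\leq7$, so $\Theta(I)\geq15/11$ by
Proposition~\ref{points}(ii). Thus $E>3$.

Suppose that $\zeta=0$. By Proposition~\ref{points}(iii) we may assume that $I$
consists of at most four indices with distinct positions. If $\bar F$ is smooth
at all $\bar p_j$, then formula (6) for the empty set shows that $\eta$ is
regular, and so is $\omega$.

Otherwise let $\bar F$ be singular at $\bar p_j$, and put $I'=I\cup\{j\}$. By
Lemma~\ref{hessian} the positions of $I'$ are distinct and no five are
collinear. So they impose independent conditions on cubics, and some cubic
through them is smooth at $\bar p_j$. Say its $x$-derivative there is non-zero.
Use (6) for $I'$ with a minor that is a unit. By (5), modulo the $dx_i,dy_i$
with $i\in I'$, the form $d(F_x(p_j))$ is an $\cO$-linear combination of the
$dg$, and one of its coefficients is a unit. We may substitute it for the
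corresponding $dg$. This gives $\nu(\eta)\geq v(F_x(p_j))\geq1$, and hence
$E\geq3$.
\end{section}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{section}{Quartics that reduce to a double conic}\label{square}
Now let $e>0$. The terms of $F^*$ whose monomials are squares add up to $S^2$,
where $S$ is a conic over $\cO^{1/2}$. We have
$$
v(S)=0,\qquad v(S(p_i))\geq e/2,\qquad S|_\ell=\pi^{\lambda/2}q . \eqno(7)
$$
In particular all $\bar p_i$ lie on $\bar S$. By stability no conic through
them is a double line.

Let $I$ have ten or eleven elements. Evaluation of conics at the $p_i$ with
$i\in I$ is a matrix of rank $6$ over $\cO_I=\cO\cap k(p_i:i\in I)$. There are
at least four positions and they are not collinear. So the elementary divisors
have valuations $0,0,0,0,d_I,\mu_I$ with $d_I\leq\mu_I$. This means that there
is a basis $Q_1,\ldots,Q_6$ of the conics over $\cO_I$ such that
$$
\min_{i\in I}v\Big(\sum_rc_rQ_r(p_i)\Big)=
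\min\{v(c_1)+\mu_I,\ v(c_2)+d_I,\ v(c_3),\ldots,v(c_6)\} \eqno(8)
$$
for $c_r$ in any valued extension of $K$. For the set of all eleven indices we
write $d_0$ and $\mu$. Then $d_I\geq d_0$ and $\mu_I\geq\mu$, and
$v(C_J)\geq d_I+\mu_I$ for $J\subset I$. By (7) we have $e\leq2\mu$.

\begin{lemma}\label{rho2}
Let $s$ be the least non-negative integer with $s\geq(e-\lambda)/2$. Then
$\rho\geq2s-d_0$.
\end{lemma}
\begin{proof}
Write $S=\sum c_rQ_r$ in the basis for all eleven points. By (7) and (8) we have
$v(c_2)\geq e/2-d_0$ and $v(c_r)\geq e/2$ for $r\geq3$. Choose the basis in
Lemma~\ref{rho} so that $r_1$ kills $Q_1|_\ell$ and $Q_2|_\ell$, and $r_2$ kills
$Q_1|_\ell$. Then $v(r_1(q))\geq s$ and $v(r_2(q))\geq s-d_0$.
\end{proof}

\begin{lemma}\label{pencil}
If $|I|=10$ and $d_I>0$, then $I$ contains a triple of depth at least $d_I$. If
$d_0>0$, then there are three triples, each of depth at least $d_0$.
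\end{lemma}
\begin{proof}
The positions are base points of the pencil spanned by $\bar Q_1,\bar Q_2$. If
the pencil has no fixed component, there are exactly four positions, and they
are reduced base points. Ten indices in four positions include a triple, and
eleven include three triples. If the pencil has a fixed line, there is only one
base point off that line, and it is reduced. By stability $|I|=10$ and this
point carries a triple.

At a reduced base point the gradients of $\bar Q_1$ and $\bar Q_2$ are
independent. So for $i,j$ in a triple at such a point, the inequalities
$v(Q_r(p_i)-Q_r(p_j))\geq d_I$ for $r=1,2$ give the bound on the depth.
\end{proof}

We shall apply Lemma~\ref{split} to the complement of a single index $j$.
Lemma~\ref{hessian} provides indices of cost at most $e$, but this is not good
enough when $e$ is close to $2\mu$. In that range we differentiate along the
conic.

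\begin{lemma}\label{polar}
Suppose that $e>\mu$. Let $Q$ be a conic over $\cO$ with $v(Q)=0$ and
$v(Q(p_i))\geq\mu$ for all $i$. Then for some $j$ the Jacobian
$F^*_xQ_y+F^*_yQ_x$ has valuation at most $2\mu$ at $p_j$.
\end{lemma}
\begin{proof}
As $\bar Q$ is not a double line, there are coordinates $X,Y,W$ over $\cO$ with
$Q=XY+c_1X^2+c_2Y^2+c_3W^2$. Euler's relation gives
$\nabla F^*\times\nabla Q=F^*_W\cdot(X,Y,W)$. So the Jacobian at $p_j$ is a unit
times $F^*_W(p_j)$.

In the module of cubics that are even in $W$ choose a complement to
$\cO\,QX+\cO\,QY$. The non-square terms of $F^*$ can be written as
$XYA_0+W(QL+P)$. Here $A_0$ is a combination of $X^2,Y^2,W^2$, the form $L$ is
linear in $X,Y$, the cubic $P$ lies in the complement, and all three have
valuation at least $e$. Then
$$
F^*=S_1^2+Q\,(A_0+WL)+WP,\qquad F^*_W=QL+P,
$$
for a conic $S_1$ over $\cO^{1/2}$ with $v(S_1)=0$. The terms divisible by $Q$
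have valuation at least $\mu+e>2\mu$ at every $p_i$. If $v(P)>2\mu$, then
$v(S_1(p_i))>\mu$ for all $i$, which contradicts (8). So $v(P)\leq2\mu$. It
remains to show that the reduction $P_0$ of $\pi^{-v(P)}P$ does not vanish at
all the $\bar p_i$. Note that $P_0$ is even in $W$ and is not divisible by
$\bar Q$.

If $\bar c_3\neq0$, we eliminate $W^2$ and find that $P_0$ agrees on $\bar Q$
with a non-zero cubic in $X,Y$. Each ratio $(X:Y)$ belongs to a single point of
$\bar Q$. So $P_0$ vanishes at no more than three positions. If $\bar c_3=0$,
then $\bar Q$ is a pair of lines through $(0:0:1)$. On each of them $P_0$ has
the shape $u(\beta_1u^2+\beta_2W^2)$. So its zeros on $\bar Q$ are contained in
three points, or in a line and a point. In all cases at most ten of the
$\bar p_i$ are zeros.
\end{proof}

\begin{lemma}\label{choice}
There are an index $j$, with complement $I$, and an integer $d\geq d_0$ such
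that $j$ has cost at most $(e+\mu+d)/2$ and
$$
\sum_{\Delta\subset I}\delta(\Delta)\geq d+d_0,\qquad
\gamma\geq\frac32\,\mu+\frac{15}{22}\,d .
$$
\end{lemma}
\begin{proof}
If $e>\mu$, take $Q$ as in Lemma~\ref{polar} and let $j_0$ be the index found
there. Otherwise let $j_0$ be arbitrary. Let $I_0$ be its complement and put
$d=d_{I_0}$. All $462$ determinants $C_J$ have valuation at least $\mu$, and
the $210$ with $J\subset I_0$ have valuation at least $\mu+d$. This gives the
bound for $\gamma$. If $d>0$, fix a triple $\Delta_0\subset I_0$ of depth at
least $d$; otherwise let $\Delta_0$ be empty. By Lemma~\ref{pencil} the bound
for the depths holds for every $j\notin\Delta_0$.

Suppose that $e\leq\mu+d$. By Lemma~\ref{hessian} at least four indices have
cost at most $e$, and we take one outside $\Delta_0$.

Suppose that $e>\mu+d$, and take $j=j_0$. As $e\leq2\mu$ we have $\mu>d$. By (8)
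there are a conic $Q'$ over $\cO_{I_0}$ and a unit $c$ with $Q\equiv cQ'$ modulo
$\pi^{\mu-d}$. Hence $v(Q'(p_j))\geq\mu-d$. The coefficients of $Q'$ depend only
on the $p_i$ with $i\in I_0$. So modulo their $dx_i,dy_i$ and $dG$ we have
$$
d(Q'(p_j))\equiv\pi^{-\lambda}\,(F^*_xQ'_y+F^*_yQ'_x)(p_j)\;\alpha_j .
$$
The gradient of $F^*$ has valuation at least $e$. Replacing $Q$ by $cQ'$
therefore changes the Jacobian by a term of valuation at least
$e+\mu-d>2\mu$. So the Jacobian in the displayed formula has valuation at most
$2\mu$. It follows that $j$ has cost at most $\mu+d<(e+\mu+d)/2$.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{key}]
Take $I$ and $d$ as in Lemma~\ref{choice}. Lemmas~\ref{split} and~\ref{rho2}
give
$$
E\geq B+\Theta(I)-\frac9{11}\,d-2d_0,\qquad\text{where }
B=3\lambda+4s-\frac32\,e .
$$
If $\lambda\geq e$, then $B\geq\frac32\lambda$. If $\lambda<e$, then
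$B\geq\frac32\lambda+s$ with $s\geq1$. Thus $B\geq1$ always, and $B\geq3$ if
$\lambda\geq2$. Proposition~\ref{points}(i) gives $\Theta(I)\geq3(d+d_0)$. If
$d\geq1$ we find $E\geq1+24/11>3$.

So let $d=d_0=0$. We may assume that $\lambda\leq1$ and that $I$ contains no
triple, and it suffices to show that $\Theta(I)\geq2$.

We claim that every $\bar p_i$ on $\ell$ is a root of $\bar q$. This is clear if
$\lambda=0$. If $\lambda=1$, then the reduction of $z\,\pi G$ is a square, so
the reduction of $\pi G$ vanishes on $\ell$. Then
$\pi q(p_i)^2=z_i\,\pi G(p_i)$ has valuation at least $2$, which proves the
claim. Hence at most four indices of $I$ lie on $\ell$.

If $\zeta\leq1$, then $\Theta(I)\geq3$, because $A(I)\geq2$ by
Proposition~\ref{points}(iii). If $\zeta\geq2$ and $A(I)\geq\zeta_I$, then
$\Theta(I)\geq30/11$. This leaves the exceptional case of
Proposition~\ref{points}(ii). There $I$ has at least three positions on $m'$ and
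two on $\ell\setminus m'$, so $\bar S=m'\cup\ell$. By stability at least four of
the eleven indices lie on $\ell\setminus m'$, and at least three of these are in
$I$. Let $n\geq1$ be the least $v(z_i)$ among those in $I$. Then
$$
\Theta(I)\geq\frac{15}{11}(3n+1)-3n\geq\frac{27}{11}. \qedhere
$$
\end{proof}
\end{section}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{section}{From characteristic $2$ to characteristic $0$}
\begin{proof}[Proof of Theorem~\ref{tensor}]
A divisorial valuation of $k(V)$ has a centre on $V$, since $V$ is projective.
Near that centre $\tilde V$ is $V\times H$. Up to units, $\eta$ and $\omega$ are
the products of $\eta_V$ and $\omega_V$ with a volume form on $H$. The product
of our divisor with $H$ defines a valuation $v$ of $K$, and the orders of the
forms are unchanged. By (4) and Proposition~\ref{key}, either all factors of
$\tau$ are regular, or $\tau$ has order at least $308(E-3)\geq0$. So $\tau$ is
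regular along every divisorial valuation, and hence on every smooth model.

Suppose that $Y\times\PP^1\dashrightarrow V$ is dominant, generically finite and
separable, with $Y$ smooth. The pullback of $\tau$ is non-zero. It is regular,
because every prime divisor of $Y\times\PP^1$ induces a divisorial valuation of
$k(V)$. On a fibre $\PP^1$ the bundle $\Omega^{17}$ is $\cO(-2)$, and
$\Omega^{15}$ is a sum of copies of $\cO$ and $\cO(-2)$. So the pullback
vanishes on every fibre, a contradiction.
\end{proof}

We use the ruled residue theorem of Nagata and Ohm \cite{Ohm}. It says that for
a valuation of a field $L(t)$, with residue field $\kappa$, either $\kappa$ is
algebraic over the residue field of $L$, or $\kappa$ is a simple transcendental
extension of a field containing it.

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{model} it remains to exclude a dominant map
$Y\times\PP^1\dashrightarrow V_{\CC}$ of odd degree. Such a map is defined over
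a finitely generated field. We embed that field in a finite extension $K_0$ of
the fraction field of the Witt ring of $k=\overline{\FF}_2$.

Fix $p_1,\ldots,p_4$ and take affine coordinates for the other points and for
$\ell$ and $q$. Then $\Phi=0$ is a hypersurface over the ring of integers of
$K_0$. By (3) it is smooth at the generic point of $V_k$. Its local ring there
defines a discrete valuation of $K_0(V)$ with residue field $k(V_k)$.

The extension $K_0(Y)(t)$ of $K_0(V)$ is separable of odd degree. So some
extension of this valuation has odd residue degree. Its residue field $\kappa$
is finite and separable over $k(V_k)$, and has transcendence degree $17$ over
$k$. The residue field of $K_0(Y)$ has transcendence degree at most $16$. Hence
$\kappa=\kappa_1(t')$ for some field $\kappa_1\supset k$ and some $t'$
transcendental over it. Thus $V_k$ is separably uniruled, contrary to
Theorem~\ref{tensor}.
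\end{proof}

\begin{remark}
In characteristic $2$ the variety $V$ is unirational. Indeed, over the rational
field $k(T)^{1/2}$ the form $\Phi$ is the square of a linear form in $q$. The
resulting parametrization is purely inseparable.
\end{remark}

\begin{remark}
The tensor $\tau$ is not a differential form, and our argument does not decide
whether the complex variety $\cS^-_{3,11}$ is stably rational. Nor does it
decide whether it is unirational. By Theorem~\ref{main} any generically finite
unirational parametrization has even degree.
\end{remark}
\end{section}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
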